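\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Mod}[1]{\ (\textup{mod}\ #1)}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\providecommand{\sym}{\operatorname{sym}}

\begin{document}

\title[The second moment of $L(\sym^2f\times g,1/2)$]{The second moment of $L(\sym^2f\times g,1/2)$ and the rate of quantum unique ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the mean Lindel\"of estimate for the second moment of $L(\sym^2f\times g,1/2)$, where $f$ runs over Maa{\ss} or holomorphic Hecke eigenforms of level one with spectral parameter or weight at most $T$. This gives the optimal bound for the fourth moment of the error term in quantum unique ergodicity. In particular, the mass of $f$ equidistributes with a power saving for all but $O(T^{\epsilon})$ of these $\asymp T^2$ forms.
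\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\F$ be the set of all Hecke--Maa{\ss} cusp forms and all holomorphic Hecke cusp forms for $SL_2(\Z)$. For $f\in\F$ we write $\lambda_f(n)$ for the normalized Hecke eigenvalues and $t_f$ for the spectral parameter or the weight. There are $\asymp T^2$ forms of either kind with $t_f\le T$. The series
\begin{equation*}
L(\sym^2f,s)=\zeta(2s)\sum_{n\ge1}\frac{\lambda_f(n^2)}{n^s}
\end{equation*}
is the $L$-function of a cusp form on $GL_3$ \cite{GJ}. For a fixed $g\in\F$ the convolution $L(\sym^2f\times g,s)$ has degree six and conductor $\asymp t_f^4$.

Let $\nu$ be the hyperbolic probability measure on the modular surface and $\Delta$ the positive Laplacian. Let $\nu_f$ be the probability measure proportional to $|f|^2\nu$, or to $y^k|f|^2\nu$ if $f$ has weight $k$. We measure the equidistribution of $\nu_f$ by
\begin{equation*}
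\mathcal{D}_A(f):=\sup_{\psi}\frac{|\nu_f(\psi)-\nu(\psi)|}{\|(1+\Delta)^A\psi\|_{\infty}},
\end{equation*}
where $\psi\neq0$ runs over smooth compactly supported functions on the surface.

\begin{thm}\label{thm moment}
For every $\epsilon>0$ there is an $A$ such that for all $g\in\F$, $\tau\in\R$ and $T\ge1$
\begin{align}
\sum_{t_f\le T}|L(\sym^2f\times g,1/2)|^2&\ll_{\epsilon}t_g^AT^{2+\epsilon},\label{moment cusp}\\
\sum_{t_f\le T}\Bigl(\int_{\tau}^{\tau+1}t^4|L(\sym^2f,1/2+it)|^2dt\Bigr)^2&\ll_{\epsilon}(1+|\tau|)^AT^{2+\epsilon}.\label{moment eis}
\end{align}
\end{thm}

\begin{thm}\label{thm QUE}
For every $\epsilon>0$ there is an integer $A$ such that
\begin{equation*}
\sum_{t_f\le T}\mathcal{D}_A(f)^4\ll_{\epsilon}T^{\epsilon}.
\end{equation*}
\end{thm}

In the $T$-aspect both theorems are as strong as what the Lindel\"of hypothesis would give. Chebyshev's inequality turns them into bounds for exceptional sets.

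\begin{cor}
Let $\delta,\epsilon>0$ and let $A$ be as in Theorem \ref{thm QUE}. Then $\mathcal{D}_A(f)\le t_f^{-\delta}$ for all but $O(T^{4\delta+\epsilon})$ forms with $t_f\le T$. In particular, outside a set of $O(T^{4\delta+\epsilon})$ weights $k\le T$, this inequality holds for every Hecke eigenform of weight $k$. For a fixed $g$, the subconvex bound $|L(\sym^2f\times g,1/2)|\le t_f^{1-\delta}$ fails for $O(T^{2\delta+\epsilon})$ forms with $t_f\le T$.
\end{cor}

The convergence $\nu_f\to\nu$ is due to Lindenstrauss \cite{Lin} and Soundararajan \cite{So} for Maa{\ss} forms, and to Holowinsky and Soundararajan \cite{HS} for holomorphic forms. The known rates are logarithmic; see \cite{HS} and the recent work of Huang \cite{Hu}, which also reports on independent results of Thorner and Zenz. The variance estimates of Luo and Sarnak \cite{LS1,LS2} allow $T^{1+2\delta+\epsilon}$ exceptions to the rate $t_f^{-\delta}$, and so do not exclude an exception in every weight. Their short interval version \cite{Ju} allows the same total number. To my knowledge, the best earlier bound for the left-hand side of \eqref{moment cusp} was $T^{3+\epsilon}$, which comes from the first moment and convexity. For $L(\sym^2f,1/2)$ itself the first three moments are treated in \cite{Bal,KY,DK,BF1,BF2}. A single term of \eqref{moment cusp} recovers the convexity bound, so subconvexity for every $f$ is not obtained here.

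The proof has two parts. In Section \ref{sec:explicit formula} we express the twisted first moment in terms of the values $L(g\times\chi_n,s)$ and the Weyl sums
\begin{equation*}
\T(n;r):=\sum_{\substack{x\Mod{2r}\\x^2\equiv n\Mod{4r}}}e\Bigl(\frac{x}{2r}\Bigr).
\end{equation*}
This is a cuspidal counterpart of Balkanova's explicit formula \cite{Bal} followed by Voronoi summation for Zagier's series, the route taken by Balkanova and Frolenkov \cite{BF1,BF2}. Khan and Young \cite{KY} also dualize the sum over the modulus, and the shape of the result is suggested by Nelson's decomposition of $|\theta|^2$ \cite{Nel}. The point of our formula is that the twist appears as the modulus of a single Weyl sum. In Section \ref{sec:mean square} we prove that the sum over this modulus has square-root cancellation.

\begin{thm}\label{thm Weyl}
Let $g\in\F$ and let $W$ be smooth and supported in $[1,2]$. For $D,N\ge1$ we have
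\begin{equation*}
\sum_{|n|\le D}\Bigl|\sum_r\lambda_g(r)\T(n;r)W(r/N)\Bigr|^2\ll_{g,W,\epsilon}N^{1+\epsilon}(D+N).
\end{equation*}
\end{thm}

The proof of Theorem \ref{thm Weyl} plays a functional equation against monotonicity and then iterates. This scheme comes from Heath-Brown's quadratic large sieve \cite{HB}; see also Young \cite{Y}. The two parts are combined in Section \ref{sec:main thms}.

\section{Preliminary results}\label{sec:prelim}

We write $e(x)=\exp(2\pi ix)$, $\tilde F(s)=\int_0^\infty F(x)x^{s-1}dx$ and $\hat F(y)=\int F(x)e(-xy)dx$. A star restricts a sum to reduced residues, and $\bar x$ is the inverse of $x$. Partitions of unity have the form $\sum_NU_0(x/N)=1$, where $U_0$ is smooth and supported in $[1,2]$ and $N$ runs over the powers of $\sqrt2$.

\subsection{Voronoi summation}
From now on $g$ is either an element of $\F$ or the Eisenstein series $E_t=E(\cdot,1/2+it)$. For the latter, $t_g=t$ and $\lambda_g(n)=\sum_{ab=n}(a/b)^{it}$. Let $\eta$ be a completely multiplicative function on the positive rationals with $\eta(p)+\eta(p)^{-1}=\lambda_g(p)$ and $|\eta(p)|\ge1$. For $E_t$ with $t$ real we take $\eta(n)=n^{it}$. Then $\lambda_g(n)=\sum_{m_1m_2=n}\eta(m_2/m_1)$. Since $|\eta(p)|^2\le1+\lambda_g(p)^2$, the Kim--Sarnak bound \cite{Kim} and the Rankin--Selberg theory give
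\begin{equation}\label{eta bounds}
|\eta(n)|\le n^{7/64},\qquad\sum_n|\eta(n)|^2n^{-1-\epsilon}\ll(1+|t_g|)^{O(1)}.
\end{equation}

For $(b,q)=1$ and $F\in C_c^\infty(0,\infty)$ the Voronoi formula (see \cite[Appendix A]{KMV} and \cite[Chapter 4]{IK}) reads
\begin{equation}\label{Voronoi}
\sum_{n\ge1}\lambda_g(n)e\Bigl(\frac{bn}q\Bigr)F(n)=\mathcal{R}+\frac1q\sum_{n\neq0}\lambda_g(|n|)e\Bigl(-\frac{\bar bn}q\Bigr)\int F(y)\J_g\Bigl(\frac{ny}{q^2}\Bigr)dy.
\end{equation}
Here $\J_g$ is the Bessel kernel of $g$. We have $\mathcal{R}=0$ for cusp forms and $\mathcal{R}=\sum_\pm\zeta(1\pm2it)q^{-1\mp2it}\tilde F(1\pm it)$ for $E_t$. The Mellin--Barnes integral for $\J_g$ and Stirling's formula show that for $W$ supported in $[1,2]$ and $|\Im t_g|<1/2$
\begin{equation}\label{Hankel}
(y\partial_y)^j\int W(x)\J_g(xy)dx\ll(1+|t_g|)^J\|W\|_{C^J}|y|^{-|\Im t_g|-\epsilon}(1+|y|)^{-A},
\end{equation}
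where $J$ depends on $j$ and $A$. We will need \eqref{Voronoi} in the shape of a Poisson formula in two variables.

\begin{lem}\label{lem two variables}
Let $\Xi(m_1,m_2)$ be periodic modulo $c$ and invariant under $(m_1,m_2)\mapsto(am_1,\bar am_2)$ for $(a,c)=1$. Let $\hat\Xi(h,k)=\sum_{m_1,m_2\Mod c}\Xi(m_1,m_2)e((hm_1+km_2)/c)$. Then
\begin{equation*}
\sum_{m_1,m_2\ge1}\eta\Bigl(\frac{m_2}{m_1}\Bigr)\Xi(m_1,m_2)F(m_1m_2)=\mathcal{R}+\sum_{h\ge1}\sum_{k\ne0}\eta\Bigl(\frac h{|k|}\Bigr)\frac{\hat\Xi(h,k)}{c^2}\int F(y)\J_g\Bigl(\frac{hky}{c^2}\Bigr)dy.
\end{equation*}
For cusp forms $\mathcal{R}=0$. For $E_t$ the term $\mathcal{R}$ is the sum of the residues at $s=1\pm it$ of $\tilde F(s)\sum\eta(m_2/m_1)\Xi(m_1,m_2)(m_1m_2)^{-s}$.
\end{lem}
\begin{proof}
The right-hand side does not change if $c$ is replaced by a multiple. Once $(m_1,c)$ and $(m_2,c)$ are fixed, $\Xi$ depends only on $m_1m_2$ modulo $c^2$. By M\"obius and Fourier inversion we may therefore assume that $\Xi=1_{d_1|m_1}1_{d_2|m_2}e(bm_1m_2/(d_1d_2q))$ with $(b,q)=1$, and that $c=d_1d_2q$. Then $\hat\Xi$ is supported on the pairs $(d_2h',d_1k')$, where it equals $d_1d_2q\,e(-\bar bh'k'/q)$. The claim is now \eqref{Voronoi} for the function $F(d_1d_2y)$, multiplied by $\eta(d_2/d_1)$.
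\end{proof}

\subsection{Weights}
We treat two cases simultaneously. In the \emph{cuspidal case} a form $g\in\F$ is fixed, $\int\ldots dg$ means evaluation at $g$, and a \emph{weight} is a smooth function $W=W_g$ supported in $[1,2]$. In the \emph{Eisenstein case} $\int\ldots dg$ means integration over $t\in\R$ with $g=E_t$. A weight is then a family $W_g=W_t$ of such functions which is holomorphic in $|\Im t|<1/2$ and satisfies $W_0=0$. In both cases we require the norms
\begin{equation*}
\|W\|_J:=\sup\,(1+|t_g|)^J\|W_g\|_{C^J},\qquad J\ge3,
\end{equation*}
to be finite. In the Eisenstein case the supremum is over $|\Im t|\le1/2-1/J$.

The notation $X\lle Y$ means that for every $\epsilon>0$ there is a $J$ such that $|X|\ll_\epsilon P^\epsilon\mathcal{N}Y$. Here $P$ is the product of the size parameters in the statement at hand, and $\mathcal{N}$ is the product of the $J$-th norms of the weights and the $C^J$-norms of the cutoff functions occurring in $X$. Multiplication by $x^{i\tau}$ increases these norms only polynomially in $\tau$. Hence smooth functions of several variables can be separated by Mellin inversion without affecting such estimates.

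\subsection{Quadratic congruences}
A discriminant is an integer $d\equiv0,1\Mod4$. Put
\begin{equation*}
\T_h(d;c):=\sum_{\substack{x\Mod{2c}\\x^2\equiv d\Mod{4c}}}e\Bigl(\frac{hx}{2c}\Bigr),\qquad\rho_c(d):=\T_0(d;c),\qquad\upsilon_c(d):=\sum_{q|c}\mu(q)\rho_{c/q}(d),
\end{equation*}
so that $\T=\T_1$. Let $D_d(s,\eta)=\sum_c\eta(c)\upsilon_c(d)c^{-s}$ and $D_d(s)=D_d(s,1)$. We put $D_d=0$ if $d$ is not a discriminant. The following facts can be found in \cite{Z}. We have $D_0(s)=\zeta(2s-1)/\zeta(2s)$. If $d=d_0\ell^2\neq0$ with $d_0$ fundamental (possibly $1$) and $n=v_p(\ell)$, then $\sum_k\rho_{p^k}(d)x^k=R_n$, where
\begin{equation}\label{Rn}
R_0=\frac{1+x}{1-\chi_{d_0}(p)x},\qquad R_{n+1}=1+x+px^2R_n.
\end{equation}
In particular $\upsilon_c(d)\ll c^\epsilon\operatorname{sq}(c)$, where $\operatorname{sq}(c)^2$ is the largest square dividing $c$.

By \eqref{Rn} we have $R_n/R_0=(1-\chi_{d_0}(p)x)\sum_{j<n}(px^2)^j+(px^2)^n$. Together with \eqref{eta bounds} this gives, for $\Re s\ge1/2+\epsilon$,
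\begin{equation}\label{DD}
D_{d_0\ell^2}(s,\eta)D_{d_0\ell'^2}(s,\eta^{-1})=L(g\times\chi_{d_0},s)\Pi(s),\quad\Pi(s)\ll(1+|t_g|)^{O(1)}\ell^{1/4}\ell'^{\epsilon},
\end{equation}
with $\Pi$ holomorphic. The approximate functional equation and the quadratic large sieve \cite[Corollary 2]{HB} yield the standard estimate
\begin{equation}\label{HB}
\sum_{|d_0|\le D}|L(g\times\chi_{d_0},s)|^2\ll(|s|+|t_g|)^{O(1)}D^{1+\epsilon},\qquad\Re s=1/2+\epsilon.
\end{equation}

\subsection{The theta multiplier}
Let $\theta_j(z)=\sum_{x\equiv j\Mod2}e(x^2z/4)$ for $j=0,1$. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\Z)$ the vector $\theta=(\theta_0,\theta_1)^t$ satisfies $\theta(\gamma z)=(cz+d)^{1/2}\omega(\gamma)\theta(z)$ with a unitary matrix $\omega(\gamma)$. All square roots are principal. If $c\neq0$, Poisson summation gives (cf. \cite{Sh})
\begin{equation}\label{omega}
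\omega(\gamma)_{jj'}=(2ic)^{-1/2}\sum_{\substack{x\Mod{2c}\\x\equiv j\Mod2}}e\Bigl(\frac{ax^2-2xj'+dj'^2}{4c}\Bigr)
\end{equation}
for any integer representative $j'$. Since $\omega(\gamma^{-1})=\omega(\gamma)^{-1}$ for $c\neq0$, exchanging $a$ and $d$ transposes $\omega(\gamma)$.

In general $\omega(\gamma\gamma')=\pm\omega(\gamma)\omega(\gamma')$. If the lower left entries of the three matrices are non-zero, a comparison of arguments shows that the sign depends only on the signs of these entries, and that it is $+$ when the entries of $\gamma$ and $\gamma\gamma'$ have the same sign. It is also $+$ if one factor is $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, whose image is $\operatorname{diag}(1,i)$.

For $c\ge1$ and discriminants $n\equiv j$, $n'\equiv j'\Mod2$ let
\begin{equation}\label{H def}
H_c(n,n'):=\Bigl(\frac{2i}c\Bigr)^{1/2}\sumstar_{a\Mod c}\omega(\gamma)_{jj'}e\Bigl(-\frac{an+dn'}{4c}\Bigr)=H_c(n',n).
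\end{equation}
If $n'=h^2$, we take $j'=h$ in \eqref{omega}. The sum over $a$ becomes a Ramanujan sum, and we obtain Kohnen's identity \cite{Ko}
\begin{equation}\label{Kohnen}
H_c(n,h^2)=\sum_{q|(c,h)}\mu(q)\T_{h/q}(n;c/q).
\end{equation}
In particular, $H_c(n,0)=\upsilon_c(n)$ and $H_c(n,1)=\T(n;c)$.

\subsection{Trace formulas}
\begin{lem}\label{lem trace}
Let $T\ge2$, and let $f$ run over either the Maa{\ss} forms or the holomorphic forms in $\F$. There is a function $\Psi$ with
\begin{equation}\label{Psi}
x^j\Psi^{(j)}(x)\ll_j\begin{cases}T^{-39}(x+x^{20}),&0<x\le T^2,\\T^2x^{-1/2},&x\ge T^2,\end{cases}
\end{equation}
such that for every finite sequence $\mathfrak{a}(r)$
\begin{multline*}
T^{-\epsilon}\sum_{T\le t_f\le2T}\Bigl|\sum_r\mathfrak{a}(r)\lambda_f(r^2)\Bigr|^2\ll T^2\sum_r|\mathfrak{a}(r)|^2\\
+\Bigl|\sum_{l,r}\mathfrak{a}(l)\overline{\mathfrak{a}(r)}\sum_c\frac{S(l^2,r^2;c)}ce\Bigl(\frac{2lr}c\Bigr)\Psi\Bigl(\frac{lr}c\Bigr)\Bigr|.
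\end{multline*}
\end{lem}
\begin{proof}
Fix a non-zero even smooth function $w\ge0$ supported in $[-1/4,1/4]$, and put $\kappa=(w*w)^{(40)}$. The function $h_0(y)=\int\kappa(\xi)\cos(y\xi)d\xi$ is non-negative on $\R$ and positive on $(0,4]$. In the Maa{\ss} case apply the Kuznetsov formula \cite[Theorem 16.3]{IK} with the test function $Th_0(2t/T)/(t\tanh\pi t)$. In the holomorphic case sum the Petersson formula \cite[Proposition 14.5]{IK} over even $k\ge2$ against $Th_0((k-1)/T)$. All spectral terms are non-negative. Those with $T\le t_f\le2T$ have coefficient $\gg T^{-\epsilon}$ because $L(\sym^2f,1)\ll t_f^\epsilon$ \cite{Iw}.

By the integral representation of $J_{2it}-J_{-2it}$ and by the Jacobi--Anger expansion, the Bessel transforms are constant multiples of
\begin{equation*}
T^2\int\kappa(T\xi)\cos(4\pi x\cosh\xi)d\xi\quad\text{and}\quad T^2\int\kappa(T\xi)\sin(4\pi x\cos\xi)d\xi,
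\end{equation*}
where $x=lr/c$. Thus we can take $\Psi(x)=T^2\int\kappa(T\xi)e(2x(C(\xi)-1))d\xi$ with $C=\cosh$ or $C=\cos$. For $x\ge T^2$ the bound \eqref{Psi} follows by stationary phase at $\xi=0$. For $x\le T^2$ we expand the exponential. The integral $T^2\int\kappa(T\xi)(C(\xi)-1)^nd\xi$ vanishes for $n=0$. It is $O(T^{-39})$ for $n\le20$ by partial integration, and trivially $O(T^{1-2n})$ for $n>20$.
\end{proof}

\section{Explicit formula}\label{sec:explicit formula}

Let $N\ge1/2$ and let $V$ be a weight. In the Eisenstein case assume that
\begin{equation}\label{vanishing}
\tilde V_t(1\pm it)=0.
\end{equation}
We study the sum
\begin{equation*}
\mathcal{A}_f(N;V):=\int\sum_{m_1,m_2}\eta\Bigl(\frac{m_2}{m_1}\Bigr)\lambda_f(m_1^2)\lambda_f(m_2^2)V_g\Bigl(\frac{m_1m_2}N\Bigr)dg.
\end{equation*}
If $v$ is squarefree, then $w^2v$ divides $m^2$ exactly when $wv$ divides $m$. The Hecke relations therefore give $\mathcal{A}_f(N;V)=\sum_l\mathfrak{a}(l)\lambda_f(l^2)$, where
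\begin{equation}\label{a def}
\mathfrak{a}(l)=\int\sum_{w\ge1}\sum_{vm=l}\mu^2(v)\lambda_g(m)V_g\Bigl(\frac{w^2vl}N\Bigr)dg\lle|\eta(l)|\Bigl(\frac Nl\Bigr)^{1/2}
\end{equation}
and $l\le2N$. For $X\ge1$ and a smooth function $U$ supported in $[1,2]$ let
\begin{equation*}
\mathcal{O}(r):=\sum_l\mathfrak{a}(l)\sum_c\frac{S(l^2,r^2;c)}ce\Bigl(\frac{2lr}c\Bigr)U\Bigl(\frac{lr}{cX}\Bigr).
\end{equation*}
This is a piece of the off-diagonal term in the first moment of $\mathcal{A}_f(N;V)$ twisted by $\lambda_f(r^2)$.

\begin{thm}\label{thm explicit}
Let $r=r_0r_1^2\le2N$ with $r_0$ squarefree. Then
\begin{equation}\label{explicit}
\mathcal{O}(r)=(XN)^{1/2}\sum_{um=r}\frac1{u^{1/2}m}\sum_{n\ne0}B_{u,n}(m)\T(n;m)+\mathcal{E}(r),
\end{equation}
where
\begin{equation}\label{E bound}
\mathcal{E}(r)\lle(XN/r)^{1/2}+NX^{-1/2}r_1|\eta(r_0)|.
\end{equation}
The functions $B_{u,n}$ are smooth and do not depend on $r$. For $D\ge1$, $1/2\le R\le N/u$ and each fixed $j$ they satisfy
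\begin{equation}\label{B bound}
\sum_{D\le|n|<2D}\ \sup_{R/2\le x\le4R}|x^jB_{u,n}^{(j)}(x)|^2\lle|\eta(u)|^2D(1+DX/R^2)^{-4}.
\end{equation}
\end{thm}

The proof needs two lemmas. The first one is Poisson summation in the modulus. Let
\begin{equation*}
\Xi_{c,r}(m_1,m_2):=S(m_1^2,m_2^2r^2;c)e(2m_1m_2r/c).
\end{equation*}
This function satisfies the hypotheses of Lemma \ref{lem two variables}.

\begin{lem}\label{lem modulus}
For $h,r\ge1$, $k\neq0$ and $G\in C_c^\infty(0,\infty)$ we have
\begin{multline*}
\sum_c\frac{\hat\Xi_{c,r}(h,k)}{c^2}G(c)=\sum_{b|(hr,k)}\frac b{(-2ihkr)^{1/2}}\sum_dH_{hr/b}(d,h^2)\upsilon_{|k|/b}(d)\\
\times\int G(y)e\Bigl(-\frac{hk}{4ry}-\frac{db^2y}{4hkr}\Bigr)\frac{dy}{y^{1/2}},
\end{multline*}
where $d$ runs over all discriminants.
\end{lem}
\begin{proof}
Opening the Kloosterman sum, we find that
\begin{equation}\label{Zagier}
\frac1c\sum_{m\Mod c}S(m^2,l^2;c)e\Bigl(\frac{mn}c\Bigr)=\frac1c\sumstar_{a\Mod c}\sum_{y\Mod c}e\Bigl(\frac{a(y^2+ny+l^2)}c\Bigr)=\upsilon_c(n^2-4l^2).
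\end{equation}
Thus the sum over $m_1$ in $\hat\Xi_{c,r}(h,k)$ equals $cH_c(h^2+4hm_2r,0)$. Inserting \eqref{H def} and summing over $m_2$, we obtain
\begin{equation*}
\frac{\hat\Xi_{c,r}(h,k)}{c^2}=\Bigl(\frac{2i}c\Bigr)^{1/2}\sumstar_{\substack{a\Mod c\\ahr\equiv k\Mod c}}\omega(\gamma)_{h0}\,e\Bigl(-\frac{ah^2}{4c}\Bigr).
\end{equation*}
The congruence means that $a/c-k/(hrc)$ is a reduced fraction $a_1/q$ with $q=hr/b$ for some $b|hr$. Write $\gamma=\gamma_1\gamma'$ with $\gamma_1=\left(\begin{smallmatrix}a_1&*\\q&d_1\end{smallmatrix}\right)$. The first column $(a',c')$ of $\gamma'$ satisfies $c'=-k/b$ and $c=qa'+d_1c'$. So the sum over $c$ and $a$ becomes a sum over $b|(hr,k)$, over $a_1$ modulo $q$, and over all integers $a'$ coprime to $c'$. Moreover,
\begin{equation*}
\omega(\gamma)_{h0}=\sum_{j=0,1}\omega(\gamma_1)_{hj}\omega(\gamma')_{j0},\qquad e\Bigl(-\frac{ah^2}{4c}\Bigr)=e\Bigl(-\frac{a_1h^2}{4q}\Bigr)e\Bigl(-\frac{hk}{4rc}\Bigr).
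\end{equation*}
By \eqref{omega} and Poisson summation in $a'$, any $F\in C_c^\infty(0,\infty)$ satisfies
\begin{equation*}
\sum_{(a',c')=1}\omega(\gamma')_{j0}F(qa'+d_1c')=\frac1{q(2ic')^{1/2}}\sum_{d\equiv j\Mod4}\upsilon_{|c'|}(d)e\Bigl(-\frac{dd_1}{4q}\Bigr)\int F(y)e\Bigl(\frac{d\,y}{4qc'}\Bigr)dy.
\end{equation*}
The remaining sum over $a_1$ is $(q/2i)^{1/2}H_q(h^2,d)$, and $qc'=-hkr/b^2$.
\end{proof}

The second lemma separates $h$ from $r$.

\begin{lem}\label{lem identity}
Let $d\ne0$ be a discriminant and let $b,r\ge1$. For $u|r$ write $b/u=b_1/u_1$ in lowest terms. Then, as formal Dirichlet series,
\begin{equation}\label{identity}
\sum_{v|r}\frac{\mu^2(v)}{v^s}\sum_{h:\ b|hr}\frac{H_{hr/b}(d,h^2)}{h^s}=\sum_{u|r}b_1^{-s}u_1^{1-s}D_{d/u_1^2}(s)\T\Bigl(\frac{db^2}{u^2};\frac ru\Bigr).
\end{equation}
\end{lem}
\begin{proof}
Multiply both sides by $\zeta(s)$. By \eqref{Kohnen} this replaces $H_{hr/b}(d,h^2)$ by $\T_h(d;hr/b)$. Let $\Theta=db^2/(4r^2)$, let $e_p$ be the standard character of $\mathbb{Q}_p/\Z_p$, and put
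\begin{equation*}
I_k=\int_{v_p(z^2-\Theta)\ge k}e_p(z)dz.
\end{equation*}
The substitution $z=bx/(2r)$ and the Chinese remainder theorem give $\T_h(d;hr/b)=h\prod_pI_{v_p(hb/r)}$. In the same way $\T(db^2/u^2;r/u)=\prod_pI_{v_p(u/r)}$ whenever $d/u_1^2$ is a discriminant. Hence both sides are Euler products.

Fix $p$ and let $x=p^{-s}$ and $t=v_p(r/b)$. Let $n$ be as in \eqref{Rn}, and put $R_j=0$ for $j<0$. Let $\iota=1$ if $p|r$ and $\iota=0$ otherwise. Writing $y^+=\max(y,0)$, we must show that
\begin{equation}\label{local}
(1+\iota x)\sum_{j\ge(-t)^+}(px)^jI_{j-t}=\sum_{k=-v_p(r)}^0x^{(-t-k)^+}(px)^{(t+k)^+}R_{n-(t+k)^+}I_k.
\end{equation}
Up to the square of a unit, $4\Theta=d_0p^{2m}$ with $m=n-t$.

Suppose that $m\ge0$. After the shift $z=2\Theta+y$ the polynomial $z^2-\Theta$ is monic and integral in $y$, of discriminant $4\Theta$. With $\sigma=e_p(2\Theta)$ we get $p^kI_k=\sigma\rho_{p^k}(4\Theta)$ for $k\ge0$, $I_{-1}=\sigma$, and $I_k=0$ for $k\le-2$. If $t\le0$, then by \eqref{Rn} both sides of \eqref{local} equal $\sigma(1+\iota x)x^{-t}R_n$. If $t>0$, then \eqref{local} divided by $\sigma(px)^{t-1}$ reads $(1+x)(1+pxR_m)=R_{m+1}+pxR_m$, which is \eqref{Rn}.

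Suppose that $m<0$, so that $t>0$ and $\iota=1$. Now $z^2-\Theta=p^{2m}Q(y)$, where $y=p^{-m}z+\mathrm{const}$ and $Q$ is monic and integral with fundamental discriminant. For $k<m$ the domain of integration is invariant under translation by $p^{-1}\Z_p$, and so $I_k=0$. For $k\ge m$ we have $p^{k-m}I_k=\chi_{d_0}(p)^{k-m}I_m$. Indeed, the roots of $Q$ lift uniquely if $\chi_{d_0}(p)=1$, there are none modulo $p$ if $\chi_{d_0}(p)=-1$, and there are none modulo $p^2$ if $\chi_{d_0}(p)=0$. Both sides of \eqref{local} thus equal $(px)^nR_0I_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm explicit}]
We fix $g$, with $t\neq0$ real in the Eisenstein case, and integrate over $g$ at the end. Selberg's identity $S(m,n;c)=\sum_{q|(m,n,c)}qS(mn/q^2,1;c/q)$ and the associativity of the Hecke relations show that
\begin{equation*}
\sum_{q|(m_1^2,m_2^2,c)}qS(m_1^2m_2^2/q^2,r^2;c/q)
\end{equation*}
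is symmetric in $m_1,m_2,r$. Exchanging the roles of $m_1$ and $r$, we get
\begin{equation}\label{O1}
\mathcal{O}(r)=\sum_{wr'=r}\sum_{v|r'}\mu^2(v)\eta(wv)\sum_c\frac1c\sum_{m_1,m_2}\eta\Bigl(\frac{m_2}{m_1}\Bigr)\Xi_{c,r'}(m_1,m_2)V\Bigl(\frac{wvm_1m_2}N\Bigr)U\Bigl(\frac{m_1m_2r'}{cX}\Bigr).
\end{equation}
We apply Lemma \ref{lem two variables} to the innermost sum.

\emph{The residues.} These occur only for $g=E_t$. By \eqref{Zagier} the mean value of $\Xi_{c,r'}$ over $m_1$ is $\upsilon_c(0)$. So the residue at $s=1-it$ contributes
\begin{equation*}
\zeta(1-2it)\sum_{wr'=r}\sum_{v|r'}\mu^2(v)(wv)^{it}\int V\Bigl(\frac{wvy}N\Bigr)y^{-it}\sum_c\frac{\upsilon_c(0)}cU\Bigl(\frac{yr'}{cX}\Bigr)dy.
\end{equation*}
Since $D_0(s)=\zeta(2s-1)/\zeta(2s)$, the sum over $c$ is a constant plus $O((X/yr')^{1/2})$. The constant contributes nothing by \eqref{vanishing}, and the pole of $\zeta(1-2it)$ is cancelled because $V_0=0$. The total is $\lle(XN/r)^{1/2}$. By the symmetry in $m_1$ and $m_2$, the residue at $1+it$ gives the same expression with $it$ replaced by $-it$.

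\emph{The dual sum.} We apply Lemma \ref{lem modulus}, write $k=\pm bc$ with a new variable $c\ge1$, and replace $y$ by $h|k|X/(r'y)$ in the integral. The rest of \eqref{O1} becomes
\begin{multline}\label{O2}
\sum_\pm\sum_{wr'=r}\sum_{v|r'}\mu^2(v)\sum_{h,c\ge1}\sum_{b|hr'}\sum_d\frac{bX^{3/2}}{(\mp2i)^{1/2}r'^2}\,\eta\Bigl(\frac{wvh}{bc}\Bigr)\\
\times H_{hr'/b}(d,h^2)\upsilon_c(d)I_\pm\Bigl(\frac{wvhbcX^2}{r'^2N},\frac{db^2X}{r'^2}\Bigr),
\end{multline}
where
\begin{equation*}
I_\pm(z,\delta)=\int_0^\infty\int V\Bigl(\frac{zx}y\Bigr)U(x)\J_g(\pm xy)dx\;e\Bigl(\mp\frac y{4X}\mp\frac\delta{4y}\Bigr)\frac{dy}{y^{3/2}}.
\end{equation*}
By Mellin inversion $I_\pm(z,\delta)=\frac1{2\pi i}\int\tilde V(s)z^{-s}\Omega_s^\pm(\delta)ds$, where $\Omega_s^\pm$ is the same double integral with $(y/x)^s$ in place of $V(zx/y)$. According to \eqref{Hankel}, the inner integral in $\Omega^\pm_s$ decays rapidly in $y$. On the factor $e(\mp\delta/4y)$ the operator $\delta\partial_\delta$ acts as $-y\partial_y$. Since $X\ge1$, partial integration in $y$ gives
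\begin{equation}\label{Omega}
(\delta\partial_\delta)^j\Omega_s^\pm(\delta)\ll(|s|+|t_g|)^J\|U\|_{C^J}(1+|\delta|)^{-A},\qquad1/2+\epsilon\le\Re s\le3.
\end{equation}
On the line $\Re s=3$ all sums in \eqref{O2} converge absolutely.

\emph{The terms with $d=0$.} Here we use $I_\pm(z,0)\lle z^{-1-\epsilon}$ and $H_{hr'/b}(0,h^2)\ll(hr)^{\epsilon/4}\operatorname{sq}(hr)$. If $h=h_0h_1^2$ with $h_0$ squarefree, then $\operatorname{sq}(hr)=h_1r_1(h_0,r_0)$. By \eqref{eta bounds} these terms contribute
\begin{equation*}
\lle\frac N{X^{1/2}}\sum_h\frac{|\eta(h)|\operatorname{sq}(hr)}{h^{1+\epsilon/2}}\lle\frac N{X^{1/2}}r_1|\eta(r_0)|.
\end{equation*}
This proves \eqref{E bound}.

\emph{The terms with $d\neq0$.} The sum over $c$ is $D_d(s,\eta^{-1})$. The sum over $v$ and $h$ is given by Lemma \ref{lem identity}, with $\eta(p)p^{-s}$ substituted for $p^{-s}$. Write the divisors of $r'$ as $r'=u_0m$, let $b/u_0=b_1/u_1$ in lowest terms, and put $u=wu_0$ and $n=db^2/u_0^2$. Then $d/u_1^2=n/b_1^2$. We arrive at \eqref{explicit}, where $(XN/u)^{1/2}m^{-1}B_{u,n}(m)$ is the sum of the integrals
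\begin{multline*}
\frac{bX^{3/2}\eta(wb_1u_1/b)}{(\mp2i)^{1/2}(u_0m)^2}\frac1{2\pi i}\int_{(3)}\tilde V(s)\Bigl(\frac{u_0^2m^2N}{wbX^2}\Bigr)^sb_1^{-s}u_1^{1-s}\\
\times D_{n/b_1^2}(s,\eta)D_{nu_0^2/b^2}(s,\eta^{-1})\Omega_s^\pm\Bigl(\frac{nX}{m^2}\Bigr)ds
\end{multline*}
over both signs, over $wu_0=u$ and over $b^2|nu_0^2$. There are $O(|nu|^\epsilon)$ terms, and each is smooth in the real variable $m$.

We move the contour to $\Re s=1/2+\epsilon$. By \eqref{DD} there are poles only if $g=E_t$ and $n$ is a square, and then they are cancelled by \eqref{vanishing}. Since $bu_1/b_1=u_0$, the powers of $b,b_1,u_0,u_1,w,m,N,X$ combine to give $\lle(XN/u)^{1/2}m^{-1}$. Since $b_1|b$ and $u_1|u_0$, we have $|\eta(wb_1u_1/b)|\le|\eta(u)|$. For $n=d_0\ell^2$ the product of the two Dirichlet series is $\lle\ell^{1/4+\epsilon}|L(g\times\chi_{d_0},s)|$. Now \eqref{B bound} follows from \eqref{Omega} and \eqref{HB}.
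\end{proof}

\section{The mean square of Weyl sums}\label{sec:mean square}

For a weight $W$ and $N>0$ put
\begin{equation*}
\alpha(n;N):=n^{-1/2}\int\lambda_g(n)W_g(n/N)dg\quad\text{for }n\ge1,
\end{equation*}
and $\alpha(n;N)=0$ for $n\le0$. The complex conjugate of this sequence has the same form. The following statement contains Theorem \ref{thm Weyl}.

\begin{thm}\label{thm mean square}
For an integer $u\ge1$, $D\ge1$ and $N\ge1/2$ we have, with $P=uN$ in the definition of $\lle$,
\begin{equation*}
\sum_{|n|\le D}\Bigl|\sum_mm^{1/2}\alpha(m;N)\T(n;um)\Bigr|^2\lle N(D+uN).
\end{equation*}
\end{thm}

For $\delta=\left(\begin{smallmatrix}x&*\\k&y\end{smallmatrix}\right)\in SL_2(\Z)$ with $k\ne0$ let $z_k(x)=\omega(\delta)_{11}e(-(x+y)/4k)$. This depends only on $k$ and on $x$ modulo $k$. By \eqref{omega}--\eqref{Kohnen},
\begin{equation}\label{z}
|z_k(x)|\le1,\qquad z_k(\bar x)=z_k(x),\qquad\sumstar_{x\Mod k}z_k(x)\ll|k|^{1/2+\epsilon}.
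\end{equation}
For $K\ge1/2$, a smooth function $U$ supported in $[1,2]$ and either sign, define
\begin{equation*}
P_u(K;\alpha_1,\alpha_2):=\sum_kU\Bigl(\frac kK\Bigr)\sumstar_{x\Mod{uk}}z_{\pm uk}(x)\sum_{n_1\equiv xn_2\Mod k}\alpha_1(n_1)\alpha_2(n_2).
\end{equation*}
We call $\xi>1$ \emph{admissible} if
\begin{equation}\label{admissible}
P_u(K;\alpha_1(\cdot;N),\alpha_2(\cdot;N))\lle uK^\xi+(uKN)^{1/2}
\end{equation}
for all $u,K,N,U$, both signs and all weights $W_1,W_2$. We will show that every $\xi>1$ is admissible.

\subsection{A positive form}
Let $(a,r)=1$ with $r\neq0$, and let $\gamma=\left(\begin{smallmatrix}a&*\\r&d\end{smallmatrix}\right)\in SL_2(\Z)$. Consider the unit vector
\begin{equation*}
\mathbf{v}(a,r):=e(-d/4r)\,(\omega(\gamma)_{j1})_{j=0,1}\otimes[a:r]\in\mathbb{C}^2\otimes\ell^2(\mathbb{P}^1(\Z/u\Z)).
\end{equation*}
It does not depend on the choice of $\gamma$, and it has period $4ur$ in $a$. For a finitely supported sequence $\alpha$ on the non-zero integers, extended by zero to $\mathbb{Q}$, put
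\begin{equation*}
S_\ell(\alpha;y):=\frac1{4u}\sum_r\alpha\Bigl(\frac{\ell r}u\Bigr)\sum_{\substack{a\Mod{4ur}\\(a,r)=1}}\mathbf{v}(a,r)e\Bigl(-\frac{ay}r\Bigr).
\end{equation*}
Let $\Phi$ be either in $C_c^\infty(\R\setminus\{0\})$ or equal to $\Phi_\theta(y):=e^{-|y|/\theta}$, and define
\begin{equation}\label{HH def}
\HH(\alpha_1,\alpha_2;\Phi):=\sum_{\ell\ge1}\frac{\ell^2}u\sum_{y\in(4u)^{-1}\Z}\hat\Phi\Bigl(\frac{\ell^2y}u\Bigr)\langle S_\ell(\alpha_1;y),S_\ell(\alpha_2;y)\rangle.
\end{equation}
Note that $\hat\Phi_\theta(y)=2\theta/(1+4\pi^2\theta^2y^2)$. It follows that $\HH(\alpha,\alpha;\Phi_\theta)\ge0$ and
\begin{equation}\label{monotone}
\HH(\alpha,\alpha;\Phi_\theta)\le(\theta/\theta_0)\HH(\alpha,\alpha;\Phi_{\theta_0})\quad\text{for }\theta_0\le\theta.
\end{equation}
If $\Phi$ is smooth and supported in $[-8,8]$, then the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
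|\HH(\alpha_1,\alpha_2;\Phi(\cdot/\theta))|^2\ll\|\Phi\|_{C^2}^2\HH(\alpha_1,\alpha_1;\Phi_\theta)\HH(\alpha_2,\alpha_2;\Phi_\theta).
\end{equation}

\begin{lem}\label{lem HH}
Let each of $\alpha_1,\alpha_2$ be supported on integers of one sign. Assume that the two signs agree or that $\Phi(0)=0$. Then
\begin{multline*}
\HH(\alpha_1,\alpha_2;\Phi)=u\Phi(0)\sum_n|n|\alpha_1(n)\overline{\alpha_2(n)}\\
+\sum_{k\ne0}\pm\sumstar_{x\Mod{uk}}z_{uk}(x)\sum_{n_1\equiv xn_2\Mod k}\alpha_1(n_1)\overline{\alpha_2(n_2)}\,e\Bigl(\frac{n_1^2+n_2^2}{4ukn_1n_2}\Bigr)\Phi\Bigl(\frac k{n_1n_2}\Bigr),
\end{multline*}
where the sign depends only on the signs of $k,n_1,n_2$ and is $+$ if $n_1n_2>0$.
\end{lem}
\begin{proof}
By Poisson summation in $y$, the $\ell$-th term of \eqref{HH def} equals
\begin{equation*}
\sum\alpha_1\Bigl(\frac{\ell r_1}u\Bigr)\overline{\alpha_2\Bigl(\frac{\ell r_2}u\Bigr)}\langle\mathbf{v}(a_1,r_1),\mathbf{v}(a_2,r_2)\rangle\Phi\Bigl(\frac u{\ell^2}\Bigl(\frac{a_2}{r_2}-\frac{a_1}{r_1}\Bigr)\Bigr).
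\end{equation*}
The sum is over pairs of primitive vectors $(a_i,r_i)$, modulo the simultaneous translation $a_i\mapsto a_i+r_i$. The inner product vanishes unless $a_2r_1-a_1r_2=uk$ for an integer $k$. Put $n_i=\ell r_i/u$, so that the argument of $\Phi$ is $k/(n_1n_2)$. The terms with $k=0$ give the first summand, because $\sum_{r|un}\varphi(r)=u|n|$.

For $k\neq0$ write $\gamma_1=\gamma_2\delta$ with $\delta=\left(\begin{smallmatrix}x&*\\uk&y\end{smallmatrix}\right)$. The pairs are parametrized by $k$, by $x$ modulo $uk$, and by the primitive bottom row $(r_2,d_2)$ of $\gamma_2$. We have $r_1=xr_2+ukd_2$ and $r_2=yr_1-ukd_1$. Hence
\begin{equation*}
\langle\mathbf{v}(a_1,r_1),\mathbf{v}(a_2,r_2)\rangle=\pm\omega(\delta)_{11}e\Bigl(\frac{d_2}{4r_2}-\frac{d_1}{4r_1}\Bigr)=\pm z_{uk}(x)e\Bigl(\frac{r_1^2+r_2^2}{4ukr_1r_2}\Bigr).
\end{equation*}
As $\ell$ varies, $(\ell r_2,\ell d_2)$ runs once through all non-zero integer vectors. So the only condition on $n_1,n_2$ is $un_1\equiv xun_2\Mod{uk}$.
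\end{proof}

\begin{lem}\label{lem short}
Let $\xi$ be admissible. Then for $\alpha=\alpha(\pm\,\cdot\,;N)$ and all $\theta>0$
\begin{equation}\label{HH bound}
\HH(\alpha,\alpha;\Phi_\theta)\lle u(N+\theta N^{3-1/\xi}),
\end{equation}
with $P=uN$. For $\alpha_i=\alpha_i(\pm\,\cdot\,;N_i)$ with any choice of signs we have
\begin{equation}\label{P short}
P_u(K;\alpha_1,\alpha_2)\lle u(K+N_1+N_2)^{2-1/\xi}\Bigl(1+\frac{N_1+N_2}{uK}\Bigr)^C,
\end{equation}
where $C$ depends only on $\xi$ and $\epsilon$.
\end{lem}
\begin{proof}
Apply Lemma \ref{lem HH}. The first term is $\lle uN$. In the second term we localize $|k|$ to $[K,2K]$, separate the variables and use \eqref{admissible}, whose right-hand side is $\ll u(K^\xi+N)$. The factor $\Phi_\theta$ decays rapidly for $K>\theta N^2$. Therefore
\begin{equation*}
\HH(\alpha,\alpha;\Phi_\theta)\lle uN\quad\text{if }\theta\le N^{1/\xi-2},
\end{equation*}
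and \eqref{HH bound} follows from \eqref{monotone}.

Now let $\theta=K/(N_1N_2)$. Regard $U(|k|/K)e(-(n_1^2+n_2^2)/(4ukn_1n_2))$, for $k$ of the given sign, as a function of $k/(\theta n_1n_2)$, $n_1$ and $n_2$. We apply Mellin inversion in the last two variables. By Lemma \ref{lem HH} this writes $P_u$ as an integral over $\tau_1,\tau_2$ of the forms
\begin{equation*}
\HH(\alpha_1|\cdot|^{i\tau_1},\overline{\alpha_2}|\cdot|^{i\tau_2};\Phi^{\tau}(\cdot/\theta)).
\end{equation*}
Here $\Phi^\tau$ is supported in $1/8\le|y|\le8$, and for every $A$
\begin{equation*}
\|\Phi^\tau\|_{C^2}\ll\|U\|_{C^{A+2}}(1+|\tau_1|+|\tau_2|)^{-A}\Bigl(1+\frac{N_1+N_2}{uK}\Bigr)^{A+2}.
\end{equation*}
It remains to use \eqref{CS}, \eqref{HH bound} and
\begin{equation*}
\prod_{i=1,2}(N_i+\theta N_i^{3-1/\xi})=N_1N_2+K(N_1^{2-1/\xi}+N_2^{2-1/\xi})+K^2(N_1N_2)^{1-1/\xi}.
\end{equation*}
Each term on the right is $\ll(K+N_1+N_2)^{4-2/\xi}$.
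\end{proof}

\subsection{The recursion}
Since $2-1/\xi<\xi$, the bound \eqref{P short} improves on \eqref{admissible} when $N\le K$. The Voronoi formula lets us use this improvement for $N>K$ as well. By \eqref{Voronoi},
\begin{equation}\label{Voronoi alpha}
\sum_n\alpha(n;N)e\Bigl(\frac{bn}q\Bigr)=\sum_{n\in\Z}\check\alpha\Bigl(n;\frac{q^2}N\Bigr)e\Bigl(-\frac{\bar bn}q\Bigr),
\end{equation}
where for $n\neq0$
\begin{equation*}
\check\alpha(n;L)=|n|^{-1/2}\int\lambda_g(|n|)\check W_g(n/L)dg,\qquad\check W_g(y)=|y|^{1/2}\int W_g(x)\J_g(xy)\frac{dx}{x^{1/2}}.
\end{equation*}
It follows from \eqref{Hankel} that for every $y>0$ the function $U_0(x)\check W_g(\pm xy)$ is again a weight. Its norms, and those of its derivatives under $y\partial_y$, are $O((1+y)^{-A})$ times a norm of $W$.

In the cuspidal case $\check\alpha(0;L)=0$. In the Eisenstein case, for $L\ge1/N$,
\begin{equation}\label{zero mode}
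\check\alpha(0;L)=\sum_\pm\int_{\R}\zeta(1\pm2it)L^{-1/2\mp it}\tilde W_t(1/2\pm it)dt\lle\min(1,L^{-1/2}).
\end{equation}
Indeed, the integrand is holomorphic because $W_0=0$, and for $L<1$ we move the contour to $\Re(\pm it)=-1/2+\epsilon$.

\begin{lem}\label{lem recursion}
The exponent $3$ is admissible. If $\xi$ is admissible, then so is
\begin{equation*}
\xi^*:=\xi-\frac{(\xi-1)^3}{\xi^2}=2-\frac1\xi+\Bigl(1-\frac1\xi\Bigr)^2.
\end{equation*}
\end{lem}
\begin{proof}
Let $S_i(y)=\sum_n\alpha_i(n;N)e(ny)$. Then
\begin{equation}\label{E def}
E_k(x;N):=k\sum_{n_1\equiv xn_2\Mod k}\alpha_1(n_1;N)\alpha_2(n_2;N)=\sum_{q|k}\ \sumstar_{b\Mod q}S_1\Bigl(\frac bq\Bigr)S_2\Bigl(-\frac{bx}q\Bigr).
\end{equation}
Estimating the shorter side of \eqref{Voronoi alpha} trivially, we get $S_i(b/q)\lle q^{1/2}$. Thus $E_k\lle k^2$, which proves the first claim.

We turn to the second claim. By \eqref{P short} we may assume that $N>K$. Define $\check E_k(x;L)$ as in \eqref{E def}, with $\check\alpha_i(\cdot;L)$ in place of $\alpha_i(\cdot;N)$. By \eqref{Voronoi alpha}, the $q$-th term of $E_k(x;N)$ equals the $q$-th term of $\check E_k(\bar x;q^2/N)$. M\"obius inversion gives
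\begin{equation}\label{E dual}
E_k(x;N)=\sum_{qv_1v_2=k}\mu(v_1)\check E_q(\bar x;q^2v_1^2/N),
\end{equation}
and the same identity holds with $E$ and $\check E$ exchanged. Put $v=v_1v_2$ and $L=q^2v_1^2/N$. Since $z_k(\bar x)=z_k(x)$, we obtain
\begin{equation}\label{P dual}
P_u=\sum_{v_1,v_2}\frac{\mu(v_1)}v\sum_q\frac{U(qv/K)}q\sumstar_{x\Mod{uvq}}z_{\pm uvq}(x)\check E_q(x;L).
\end{equation}
Here $1/N\le L\le4K$. We split the sum at $v=Y:=K^{(1-1/\xi)^2}$.

For $v>Y$ we apply \eqref{E dual} in the opposite direction, writing $q=q'v_3v_4$. With $w=v_1v_2v_3v_4\le2K$ and $N'=N/(v_1v_4)^2$, these terms become
\begin{equation*}
\sum_{v_1v_2>Y}\sum_{v_3,v_4}\frac{\mu(v_1)\mu(v_3)}wP_{uw}\Bigl(\frac Kw;\alpha_1(\cdot;N'),\alpha_2(\cdot;N')\Bigr).
\end{equation*}
By \eqref{admissible} this is $\lle uK^\xi Y^{1-\xi}+(uKN)^{1/2}$.

For $v\le Y$ we open $\check E_q$ as a sum over $n_1\equiv xn_2\Mod q$. Consider first the terms with $n_1n_2\neq0$. We localize $|n_i|$ to $[N_i,2N_i]$ and separate the smooth dependence of $L$ on $q$. This produces sums $P_{uv}(K/v;\cdot,\cdot)$ whose weights have norms $O((1+N_i/K)^{-A})$ times norms of $W_i$. By \eqref{P short} their total is
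\begin{equation*}
\lle\sum_{v_1v_2\le Y}\frac1v\,uvK^{2-1/\xi}\lle uYK^{2-1/\xi}.
\end{equation*}

Terms with $n_1n_2=0$ occur only in the Eisenstein case. In such a term both $n_1$ and $n_2$ are divisible by $q$, so there is no dependence on $x$. By \eqref{Hankel} the sum of $|\check\alpha_i(n;L)|$ over the non-zero multiples $n$ of $q$ is $\lle L^{1/2}/q$. In view of \eqref{zero mode}, these terms contribute $\lle L^{-1/2}+q^{-1}\ll N^{1/2}/q$ to $\check E_q/q$. By the last bound in \eqref{z} they contribute $\lle(uKN)^{1/2}$ to \eqref{P dual}.

Finally, $K^\xi Y^{1-\xi}=YK^{2-1/\xi}=K^{\xi^*}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm mean square}]
We have $1<\xi^*<\xi$, and $1$ is the only fixed point of $\xi\mapsto\xi^*$. Hence finitely many applications of Lemma \ref{lem recursion} show that any given $\xi>1$ is admissible. By \eqref{HH bound} with $\theta=u/D$,
\begin{equation*}
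\HH(\alpha,\alpha;\Phi_\theta)\lle u(N+uN^2/D).
\end{equation*}
In \eqref{HH def} we keep only the terms with $\ell=1$ and $y=n/4$, where $n$ is a discriminant with $|n|\le D$. For other $n$ the Weyl sums vanish. In the terms kept, $u^{-1}\hat\Phi_\theta(y/u)\gg1/D$. Moreover $r=um$, so that $[a:r]=[1:0]$. By \eqref{H def} and \eqref{Kohnen}, one coordinate of $S_1(\alpha;n/4)$ is $\sum_m(um/2i)^{1/2}\alpha(m;N)\T(n;um)$. The theorem follows.
\end{proof}

\section{Proof of main theorems}\label{sec:main thms}

\begin{lem}\label{lem main}
Let $T\ge2$ and $1/2\le N\le T^3$. Let $V$ be a weight, satisfying \eqref{vanishing} in the Eisenstein case. Then
\begin{equation*}
\sum_{T\le t_f\le2T}|\mathcal{A}_f(N;V)|^2\lle N(T^2+N).
\end{equation*}
\end{lem}
\begin{proof}
Apply Lemma \ref{lem trace}. By \eqref{a def} and \eqref{eta bounds} the diagonal term is $\lle T^2N$. We partition $\Psi$ smoothly into pieces supported in $[X,2X]$, where $X\le4N^2$. By \eqref{Psi} and Weil's bound, the pieces with $X<1$ contribute $\lle T^{-39}N^5$. Using \eqref{Psi} again, we see that it suffices to prove
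\begin{equation}\label{goal}
\sum_r\overline{\mathfrak{a}(r)}\mathcal{O}(r)\lle NX^{1/2}(1+N/X),\qquad X\ge1.
\end{equation}
We insert \eqref{explicit}. By \eqref{a def}, \eqref{E bound} and \eqref{eta bounds}, the term $\mathcal{E}(r)$ contributes
\begin{equation*}
\lle NX^{1/2}\sum_{r\le2N}\frac{|\eta(r)|}r+\frac{N^2}{X^{1/2}}\sum_{r_0r_1^2\le2N}\frac{|\eta(r_0r_1)|^2}{r_0r_1}\lle NX^{1/2}+\frac{N^2}{X^{1/2}}.
\end{equation*}

In the main term we need $\mathfrak{a}(um)$ for a fixed $u$. Put $u'=u/(u,v)$ and $v'=v/(u,v)$ in \eqref{a def}. The Hecke relations for $g$ give
\begin{equation*}
\mathfrak{a}(um)=\sum_{w,v}\mu^2(v)\sum_{q|u'}\mu(q)1_{qv'|m}\int\lambda_g\Bigl(\frac m{qv'}\Bigr)\lambda_g\Bigl(\frac{u'}q\Bigr)V_g\Bigl(\frac mR\Bigr)dg,\qquad R=\frac N{w^2vu}.
\end{equation*}
Only the terms with $R\ge1/2$ are non-zero. The function $\lambda_g(u'/q)V_g$ is a weight, and its norms are $\ll u^{1/2+\epsilon}|\eta(u)|^{-1}$ times those of $V$. In the cuspidal case this follows from \eqref{eta bounds}. In the Eisenstein case $|\eta(u)|=1$, while $\lambda_{E_t}(n)\ll n^{1/2+\epsilon}$ throughout the strip $|\Im t|<1/2$.

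Fix $u,v,w,q$ and restrict $n$ to $D\le|n|<2D$. We separate the variables in $B_{u,n}(m)/m$ by Mellin inversion in $m$. Then we apply the Cauchy--Schwarz inequality in $n$, followed by \eqref{B bound} and by Theorem \ref{thm mean square} with $(qv',R/(qv'))$ in place of $(u,N)$. The result is
\begin{equation*}
\lle\frac{(XN)^{1/2}}{u^{1/2}R}\,u^{1/2}D^{1/2}\Bigl(1+\frac{DX}{R^2}\Bigr)^{-2}R^{1/2}(D+R)^{1/2}.
\end{equation*}
The sum over dyadic $D$ is $\lle N^{1/2}R(1+N/X)^{1/2}$. The sum over $u,v,w,q$ is then $\lle N^{3/2}(1+N/X)^{1/2}$, which proves \eqref{goal}.
\end{proof}

\subsection{Proof of Theorem \ref{thm moment}}
It is enough to sum over $T\le t_f\le2T$. Let $Z=t_g$ in the case of \eqref{moment cusp} and $Z=1+|\tau|$ in the case of \eqref{moment eis}. By the convexity bound we may assume that $Z\le T^{1/10}$. A comparison of Euler products gives
\begin{equation*}
L(\sym^2f\times g,s)=\mathcal{Z}_g(2s)\sum_{m_1,m_2}\eta\Bigl(\frac{m_2}{m_1}\Bigr)\frac{\lambda_f(m_1^2)\lambda_f(m_2^2)}{(m_1m_2)^s},
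\end{equation*}
where $\mathcal{Z}_g(s)=\sum_{a,b}\eta(a/b)^2(ab)^{-s}$ converges absolutely for $\Re s>1$. Let $s=1/2+z$, and let $\gamma_{f,g}(z)$ be the ratio of the archimedean factors at $s$ and at $1/2$. For fixed $\Re z>0$ Stirling's formula gives $\gamma_{f,g}(z)\ll(T^2(1+|t_g|)^3)^{\Re z}e^{O(|z|)}$. By the functional equation,
\begin{equation}\label{AFE}
L(\sym^2f\times g,1/2)=\frac{1\pm1}{2\pi i}\int_{(2)}\gamma_{f,g}(z)L(\sym^2f\times g,s)G(z)\frac{dz}z,
\end{equation}
where $G(z)$ is $e^{z^2}$ times an even polynomial and $G(0)=1$. Put $U_s(x)=x^{-s}U_0(x)$.

In the cuspidal case we take $G(z)=e^{z^2}$ and insert a partition of unity in $m_1m_2$. Moving the contour to the right shows that the pieces with $N>(T^2Z^3)^{1+\epsilon}$ are negligible. For the other pieces we move it to $\Re z=\epsilon$ and get
\begin{equation*}
L(\sym^2f\times g,1/2)\ll1+T^{3\epsilon}Z^{O(1)}\sum_{N\le(T^2Z^3)^{1+\epsilon}}N^{-1/2}\int_{(\epsilon)}e^{-|z|^2/2}|\mathcal{A}_f(N;U_s)||dz|.
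\end{equation*}
Now \eqref{moment cusp} follows from Lemma \ref{lem main} and Minkowski's inequality.

For $g=E_t$ the left-hand side of \eqref{AFE} is $|L(\sym^2f,1/2+it)|^2$, the sign is $+$, and $\mathcal{Z}_g(s)=\zeta(s+2it)\zeta(s-2it)$. Let $Q_t(z)=(z-1/2)^2+t^2$ and take
\begin{equation*}
G(z)=e^{z^2}\frac{(t^2+z^2)Q_t(z)Q_t(-z)}{t^2Q_t(0)^2}.
\end{equation*}
We multiply \eqref{AFE} by the non-negative function $t^4Q_t(0)^2e^{-2(t-\tau)^2}$ and integrate over $t\in\R$. The result dominates the integral in \eqref{moment eis}, up to a constant.

The operator $\nabla_t=(x\partial_x+1)^2+t^2$ multiplies $x^{-s}$ by $Q_t(z)$. We therefore use the partition
\begin{equation*}
Q_t(z)x^{-s}=\sum_NN^{-s}(\nabla_tU_s)(x/N).
\end{equation*}
As before, we discard $N>(T^2Z^3)^{1+\epsilon}$ and move the contour to $\Re z=\epsilon$. The function
\begin{equation*}
\phi_{f,z}(t)=t(t^2+z^2)Q_t(-z)\mathcal{Z}_{E_t}(2s)\gamma_{f,E_t}(z)e^{z^2-(t-\tau)^2}
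\end{equation*}
is holomorphic for $|\Im t|\le1/2$, since $t^2+z^2$ cancels the poles of the zeta functions. In this strip it is $\ll T^{3\epsilon}Z^{O(1)}e^{-(|z|^2+|t-\tau|^2)/2}$. Hence $\hat\phi_{f,z}(y)\ll T^{3\epsilon}Z^{O(1)}e^{-|z|^2/2-\pi|y|}$ uniformly in $f$. By Fourier inversion, the $N$-th piece is
\begin{equation*}
\ll T^{3\epsilon}Z^{O(1)}N^{-1/2}\int_{(\epsilon)}\int_{\R}e^{-|z|^2/2-\pi|y|}|\mathcal{A}_f(N;V^{s,y})|\,dy\,|dz|,
\end{equation*}
where $V_t^{s,y}=te^{-(t-\tau)^2}e(ty)\nabla_tU_s$. This is a weight satisfying \eqref{vanishing}, and
\begin{equation*}
\|V^{s,y}\|_J\ll(Z|s|)^{O(J)}e^{(1-2/J)\pi|y|}.
\end{equation*}
The integral over $y$ thus converges after an application of Lemma \ref{lem main} and Minkowski's inequality. This proves \eqref{moment eis}.

\subsection{Proof of Theorem \ref{thm QUE}}
Let $\|(1+\Delta)^A\psi\|_\infty=1$. By the spectral decomposition,
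\begin{equation*}
\nu_f(\psi)-\nu(\psi)=\sum_g\langle\psi,g\rangle\nu_f(g)+\frac1{4\pi}\int_{\R}\langle\psi,E_t\rangle\nu_f(E_t)dt,
\end{equation*}
where $g$ runs over the $L^2$-normalized Maa{\ss} forms in $\F$. Below $C$ denotes absolute constants. We have $\langle\psi,g\rangle\ll t_g^{-2A}$. Since $E_0=0$, the Fourier expansion gives $\|E_t\|_1\ll|t|(1+|t|)^C$, and so $\langle\psi,E_t\rangle\ll|t|(1+|t|)^{C-2A}$.

Watson's formula \cite{Wa} and the Rankin--Selberg formula, together with Stirling's formula and the bound $L(\sym^2f,1)\gg t_f^{-\epsilon}$ of \cite{HL}, give
\begin{align*}
|\nu_f(g)|^2&\ll t_f^{-1+\epsilon}t_g^C|L(\sym^2f\times g,1/2)|,\\
|\nu_f(E_t)|&\ll t_f^{-1/2+\epsilon}|t|(1+|t|)^C|L(\sym^2f,1/2+it)|.
\end{align*}
The factor $|t|$ comes from $1/\zeta(1+2it)$. Applying the Cauchy--Schwarz inequality on each unit interval, we conclude that
\begin{multline*}
t_f^{1/2-\epsilon}\mathcal{D}_A(f)\ll\sum_gt_g^{C-2A}|L(\sym^2f\times g,1/2)|^{1/2}\\
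+\sum_{\tau\in\Z}(1+|\tau|)^{C-2A}\Bigl(\int_\tau^{\tau+1}t^4|L(\sym^2f,1/2+it)|^2dt\Bigr)^{1/2}.
\end{multline*}
Take $A$ large in terms of $\epsilon$. By Minkowski's inequality and Theorem \ref{thm moment}, the $\ell^4$-norm of the right-hand side over $T\le t_f\le2T$ is $O(T^{1/2+\epsilon})$. Summing over dyadic ranges and renaming $\epsilon$ completes the proof.

\end{document}
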